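\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbf C}\newcommand{\PP}{\mathbf P}\newcommand{\K}{\mathbb K}
\newcommand{\X}{\mathcal X}\newcommand{\M}{\mathcal M}\newcommand{\QQ}{\mathcal Q}
\newcommand{\EE}{\mathcal E}\newcommand{\E}{\mathsf E}\newcommand{\HH}{\mathsf H}
\newcommand{\no}[1]{\medskip\noindent{\bf (#1)}\ }
\newcommand{\sect}[1]{\bigskip\bigskip\centerline{\bf #1}\medskip}
\newcommand{\pf}{\smallskip\noindent{\bf Proof.}\ }\newcommand{\qed}{\ {\bf q.e.d.}}
\begin{document}

\title{Birational orbits inside a fiber of the Griffiths map:\\ quartic double solids with six nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The intermediate jacobian cannot separate threefolds which lie in the same fiber of the Griffiths map. We construct a birational invariant which can: a space of holomorphic $2$-forms on the fiber, spanned by relative Gromov--Witten invariants. We compute it for quartic double solids with six nodes, where, by a result of Donagi, the general fiber is a $32$-sheeted cover of a cubic threefold. This gives a birational Torelli theorem. The very general such double solid is birational to exactly $32$ members of its family, namely its Cremona transforms. The birational classes in the fiber are therefore parametrized, generically, by the points of Donagi's cubic.
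\end{abstract}

{\sc Contents.}

I. Introduction

Q. The quantum $2$-forms of a family of threefolds

N. Six nodes and six lines

T. The twenty-one forms

F. The birational orbits in the fiber

References

\sect{I. Introduction.}

\no{I.0}{\it Orbits and fibers.}

Consider a family of rationally connected complex threefolds, and the Griffiths map $j$ which sends $X$ to its principally polarized intermediate jacobian $J(X)$. Iliev [Il] calls the set of members birational to $X$ the {\it birational orbit} of $X$. If $J(X)$ is indecomposable and is not the jacobian of a curve, the orbit lies in a fiber of $j$ [CG].

There are two classical ways to determine an orbit. One is to prove birational rigidity, as in [IM]. The other is to show that the orbit fills the fiber. This is automatic when a Torelli theorem holds. It is also the picture put forward in [Il] for Fano threefolds of genus $6$, where transformations centered at lines and conics move $X$ through a $2$-dimensional fiber; see [DIM], [DK] for later work. Neither method determines the orbit when the threefolds are not rigid and the orbit is smaller than the fiber.

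The introduction of [Il] ends with a second example of a positive-dimensional fiber, due to Donagi (see [C2], [Do], [Iz]). Quartic double solids with six nodes have $13$ moduli, and their intermediate jacobians are general abelian fourfolds. The fiber over a general $J\in\mathcal A_4$ is a $32$-sheeted cover of a cubic threefold $V$ determined by $J$. These double solids are irrational [CPS], and each node gives a conic bundle structure, so they are not rigid.

\no{I.1}{\it The birational orbit in Donagi's example.}

Our main result, Theorem (F.2), says the following.

\smallskip
{\sl Let $X$ and $X'$ be quartic double solids, each with six nodes in general linear position, and let $X$ be very general. Then $X$ and $X'$ are birational if and only if their branch quartics are related by projectivities and standard Cremona transformations centered at nodes. The orbit of $X$ has exactly $32$ elements, and it is a fiber of the covering of $V$.}

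\no{I.2}{\it The invariant.}

Let $f:\X\to B$ be a family with constant Hodge structure. Lift the cohomology of the fiber to $\X$. Then each genus $0$ Gromov--Witten invariant becomes a cohomology class on $B$. If two insertions have type $(2,1)$ and the others are even, this class can be a holomorphic $2$-form. The simplest example is $f_*(D\alpha\beta)$, with $D$ a divisor. Let $U(\X/B)$ be the span of all these forms.

We prove in Theorem (Q.2) that $U(\X/B)$ is a {\it birational invariant} of the family. The theorem applies to arbitrary rationally connected threefolds with $\mathrm{End}\,J(X)=\mathbf Z$, under a parity condition. This condition holds if the family is pulled back from a base without holomorphic $1$-forms, or if it has an involution acting by $(-1)^k$ on $H^k(X)$.

\no{I.3}{\it Structure of the paper.}

{\bf Step (i).} In section Q we prove the invariance of $U$. We factor a birational map of total spaces into blow-ups and apply Iritani's theorem. The difficulty is that the Abel--Jacobi invariants of the centers shift the quantum parameter in odd directions. We remove the shift by composing the two reflections which the parity condition provides at the two ends of the factorization.

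{\bf Step (ii).} In sections N and T we compute $U$ for the double solids. The six nodes of $X$ give the six lines through a point $x\in V$. The tangent hyperplane at $x$ contains $15$ further lines. Each of these $21$ lines contributes one summand to $U$.

{\bf Step (iii).} In section F we recover the directions of the six lines from $U$. A family of birational maps therefore gives a local automorphism of $V$ which sends lines to lines. By a theorem of Hwang it extends to an automorphism of $V$, so it is the identity.

\no{I.4}{\it Remarks.}

{\bf (a).} The idea of combining Iritani's theorem [Ir1] with weak factorization, and discarding the factors that can come from the centers, is due to Katzarkov, Kontsevich, Pantev and Yu [KKPY]. It has recently been used to prove Shokurov's irrationality conjecture for conic bundles [CKPZ]. The input of those invariants, the Hodge structure and the numerical Gromov--Witten invariants, is constant along a fiber of $j$. Our $2$-forms are in the spirit of Mumford's [Mu], and Lemma (T.2) uses Voisin's method for cycles on universal families [Vo1]. Voisin [Vo2] has shown that a very general {\it smooth} quartic double solid is stably birational to only finitely many others. In that family $j$ is generically finite.

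{\bf (b).} The geometry in section N is essentially that of Coble [Co], Donagi and Izadi. We derive the precise form which we need from Donagi's theorem on the Prym map.

{\bf (c).} In (I.1) the threefold $X'$ is arbitrary, but $X$ is very general. We do not determine the orbits of special members. The space $U$ vanishes when $\dim J(X)\le 1$.

\sect{Q. The quantum $2$-forms of a family of threefolds.}

\no{Q.0}In this section we define $U$ and prove that it is a birational invariant.

Cohomology has complex coefficients, and curve classes are taken modulo torsion. For a smooth quasi-projective variety $B$, let $H^k_{p}(B)$ be the image in $H^k(B)$ of the cohomology of a smooth compactification. It is a pure Hodge structure [De]. Its $(k,0)$-part is the space $\Omega^k[B]$ of holomorphic $k$-forms on the compactification. The {\it charge} of a class of Hodge type $(p,q)$ is $p-q$.

\no{Q.1}{\it Even families.}

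A {\it framed family} is a smooth projective morphism $f:\X\to B$ of smooth connected quasi-projective varieties, whose fibers $X$ are rationally connected threefolds, together with a subspace
$$\E=\E^{ev}\oplus\E^{2,1}\oplus\E^{1,2}\subset H^*_p(\X).$$
We require that $\E$ is spanned by classes of pure Hodge type and restricts isomorphically to $H^*(X)$. For $n\ge3$, $a_i\in\E$ and $d\in H_2(X)$, define the {\it correlator}
$$\langle a_1,\dots,a_n\rangle_d\in H^*_p(B)$$
as the direct image of $\prod ev_i^*a_i\cap[\overline M_{0,n}(\X/B,d)]^{vir}$. The virtual class is algebraic and commutes with base change [BF]. So correlators commute with base change, and their charge is the sum of the charges of the $a_i$. Also $\langle a,b,c\rangle_0=f_*(abc)$.

\no{Q.1.1}{\bf Definition.} The framed family is {\it even} if $\mathrm{End}\,J(X)=\mathbf Z$ and the $(1,0)$-component of every correlator is zero. In this case $U(\X/B)\subset\Omega^2[B]$ is the span of the $(2,0)$-components of the correlators
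$$\langle\alpha,\beta,a_1,\dots,a_n\rangle_d,\qquad \alpha,\beta\in\E^{2,1},\quad a_i\in\E^{ev},\quad n\ge1 .$$

The pull-back of an even family by any morphism $p$ is even, and its space of forms is $p^*U$.

\no{Q.1.2}{\bf Lemma.} {\sl Suppose that $f$ has trivial monodromy, that $\mathrm{End}\,J(X)=\mathbf Z$, and that an involution $\iota$ of $\X$ over $B$ acts on $H^k(X)$ by $(-1)^k$. Then $f$ has a frame on which $\iota$ acts by the same signs, and any such frame is even.}

\pf The map $H^k_p(\X)\to H^k(X)$ is an equivariant surjection of Hodge structures [De], so the frame exists. A correlator of odd degree has an odd number of odd insertions. It is invariant under $\iota$, hence zero.\qed

\no{Q.2}{\bf Theorem.} {\sl If two even families $\X\to B$ and $\X'\to B$ are birational over $B$, then $U(\X/B)=U(\X'/B)$.}

\smallskip
Write $U$ and $U'$ for the two spaces. The proof occupies the rest of the section.

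\no{Q.3}{\it Reduction to a surface without rational curves.}

We may make any base change which is injective on $\Omega^2[B]$ and keeps the families birational. By the Lefschetz theorem we may assume that $B$ is a surface. Pass to a generically finite cover whose smooth compactification is generically finite over an abelian surface. This compactification contains finitely many rational curves. Then take a double cover branched along a smooth curve which meets each of them transversally in at least four points. Now $B$ is open in a smooth projective surface $\bar B$ without rational curves.

Let $Y$ and $Y'$ be smooth projective compactifications of $\X$ and $\X'$. By weak factorization [AKMW] they are joined by a chain of smooth projective varieties, in which each step is a blow-up or blow-down with smooth connected center. Every member of the chain maps regularly to $\bar B$, because $\bar B$ has no rational curves. Its general fiber is a rationally connected threefold. The general fiber of a center has dimension at most $1$.

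\no{Q.4}{\it The essential algebra.}

Put $R=H^*(\bar B)$, and let $R_0=\bigoplus_pH^{p,0}(\bar B)$ be its quotient by the classes with $q>0$. Let $Y$ be any member of the chain or any center. All genus $0$ stable maps to $Y$ lie in fibers over $\bar B$. So a factor from $R$ can be moved from one insertion of a Gromov--Witten invariant to any other. In particular the big quantum product is $R$-bilinear, and $r*y=ry$ for $r\in R$. Linearity is always meant in the graded sense. We get two ideals for the quantum product:
$$N(Y)=\{y:\ H^{*,2}(\bar B)\cdot y=0\}\ \subset\ I(Y)=\{y:\ H^4(\bar B)\cdot y=0\}.$$
The quotient $\bar H(Y)=H^*(Y)/N(Y)$ is an $R_0$-module. Its quantum product depends on the parameter only modulo $N(Y)$.

Let $\tau$ be the universal parameter of charge $0$. Let $\K_Y$ be the fraction field of the graded power series ring $\C[[Q,\tau]]$, where $Q$ is the Novikov variable. Put
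$$\mathfrak n(Y)=H^{1,0}(\bar B)\cdot\{\hbox{classes of charge }-1\}\subset H^*(Y).$$
Let $\K\supset\K_Y$ be algebraically closed, and let $\nu\in\mathfrak n(Y)_\K$. Taylor's formula defines the product $*_{\tau+\nu}$. The expansion is finite, since a product of three classes in $H^{1,0}(\bar B)$ vanishes. Set
$$\QQ_Y(\nu)=(\bar H(Y)_\K,\ *_{\tau+\nu}).$$
This is a finite product of local supercommutative algebras. The {\it rank} of a factor is the dimension of the even part of its image in $(H^*(Y)/I(Y))_\K$. The {\it essential algebra} $\EE_Y(\nu)$ is the product of the local factors of rank at least $3$. Isomorphisms of such algebras will be $R_0\otimes\K$-linear and will preserve parity.

\no{Q.5}{\bf Lemma.} {\sl Let $\tilde Y\to Y$ be a blow-up in the chain. There are a common extension $\K$ of $\K_{\tilde Y}$ and $\K_Y$, and a linear surjection $L:\mathfrak n(\tilde Y)_\K\to\mathfrak n(Y)_\K$, such that $\EE_{\tilde Y}(\nu)\cong\EE_Y(L\nu)$ for every $\nu$. The same holds over every larger algebraically closed field.}

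\pf Let $Z$ be the center and $r$ its codimension. Iritani [Ir1, Theorem 1.1, Corollary 1.2] constructs an invertible formal change of variables
$$\Theta:H^*(\tilde Y)\to H^*(Y)\oplus H^*(Z)^{\oplus(r-1)}$$
and an isomorphism $\Psi$ of quantum $D$-modules over it. The differential $d\Theta$ is an isomorphism of big quantum algebras. Its coefficients lie in a ring $\Lambda=\C((\mathfrak q^{-1/\mathfrak s}))[[Q,\tilde\tau]]$ which contains the Novikov rings of $Y$ and $\tilde Y$. The map $\Theta$ respects parity, and it is equivariant for the grading by charge [Ir2, Proposition 8].

We claim that $d\Theta$ is $R$-linear. The operator $\Psi^{-1}$ is the positive factor in the Birkhoff factorization of $(\Psi^\circ)^{-1}M$; see [Ir1, \S5.8] and [Ir2, proofs of Proposition 8 and Lemma 10]. Here $M$ is formed from the fundamental solutions of $Y$ and $Z$, and is $R$-linear by (Q.4). The initial value $\Psi^\circ$ is formed from pull-backs and push-forwards over $Y$ and multiplications by algebraic classes, so it is also $R$-linear. The factorization is unique, and can be carried out order by order within $R$-linear operators. Hence $\Psi$ is $R$-linear. Let $\Psi_0$ be its value at loop parameter $z=0$. Compatibility with the connections gives $\Psi_0\circ(v\,*)=(d\Theta(v)\,*)\circ\Psi_0$. Taking $v\in R$, we get $d\Theta(v)=v$. Since $d\Theta$ is multiplicative, the claim follows. The higher derivatives of $\Theta$ are symmetric, so they are $R$-multilinear.

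Now restrict to parameters $\tilde\tau$ of charge $0$. Then $\Lambda$ becomes a domain containing $\C[[\tilde Q,\tilde\tau]]$. The $H^*(Y)$-components of $\Theta$, minus their constant terms, are part of a coordinate system. These constant terms have cohomological degree at least $4$. So the substitution $\tau=\tau(\tilde\tau)$ also embeds the graded ring $\C[[Q,\tau]]$ in $\Lambda$. Let $\K$ be an algebraically closed field containing $\Lambda$.

Let $L$ be the $Y$-component of $d\Theta$. It is surjective, $R$-linear and preserves charge, so it maps $\mathfrak n(\tilde Y)_\K$ onto $\mathfrak n(Y)_\K$. By multilinearity,
$$\Theta(\tilde\tau+\nu)=\Theta(\tilde\tau)+d\Theta(\nu)+\tfrac12d^2\Theta(\nu,\nu),$$
and the last term lies in $H^{2,0}(\bar B)\cdot\{\hbox{classes of charge }-2\}$. A class of charge $-2$ on $Y$ vanishes on the general fiber, so it is killed by $H^4(\bar B)$. Hence the $Y$-component of the last term lies in $N(Y)_\K$.

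Thus $d\Theta$, evaluated at $\tilde\tau+\nu$, identifies $\QQ_{\tilde Y}(\nu)$ with the product of $\QQ_Y(L\nu)$ and $r-1$ algebras on $\bar H(Z)_\K$. Being $R$-linear, it respects the ideals $I$. Finally, $H^*(Z)/I(Z)$ is a quotient of the monodromy invariant cohomology of the general fiber of $Z$. This fiber has dimension at most $1$, and its components are permuted transitively. So the factors coming from $Z$ have rank at most $2$.\qed

\no{Q.6}{\it The two ends of the chain.}

Let $\pi:Y\to\bar B$ be the compactification of $\X$. Extend the classes of $\E$ to $Y$, keeping their Hodge types. Then
$$\bar H(Y)=R_0\otimes\E .$$
Indeed, the matrix of $\pi_*(ab)$ on $\E$ is invertible over $R$. So $H^*(Y)$ is the direct sum of the free module $R\otimes\E$ and its orthogonal. A class in the orthogonal vanishes on $\X$, by Leray--Hirsch. A class in $H^{*,2}(\bar B)$ vanishes on $\bar B\setminus B$. The product of two such classes is zero, so the orthogonal lies in $N(Y)$. The annihilator of $H^{*,2}(\bar B)$ in $R$ consists of the classes with $q>0$, and the formula follows.

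Over $B$, the genus $0$ virtual classes of $Y$ are the relative ones, since $H^1(\mathcal O)=0$ on the source curves. A component in $R_0$ is determined by its restriction to $B$. So the product on $\bar H(Y)$ is given by the $R_0$-components of the correlators.

Modulo $N(Y)$ we have $\tau=\tau_0+\nu_0$. Here $\tau_0$ is the universal element of $\E^{ev}$, and $\nu_0$ takes values in $\mathfrak m=H^{1,0}(\bar B)\otimes\E^{1,2}$. The space $\mathfrak n(Y)$ maps onto $\mathfrak m$. For $\mu\in\mathfrak m_\K$, write $\QQ[\mu]$ for the algebra at the parameter $\tau_0+\mu$, and $\EE[\mu]$ for its essential part. Evenness has two consequences.

{\bf (1).} Changing the sign of the odd part of $\E$ gives $\QQ[\mu]\cong\QQ[-\mu]$.

{\bf (2).} The product of $\QQ[0]$ is $*_0+c$, where $*_0$ is the quantum product of $X$ at $\tau_0$, and $c$ takes values in $H^{2,0}(\bar B)\otimes\E_\K$. By charge, the only components of $c$, up to the order of the arguments, are
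$$\E^{ev}\times\E^{2,1}\to H^{2,0}(\bar B)\otimes\E^{1,2}_\K,\qquad
\E^{2,1}\times\E^{2,1}\to H^{2,0}(\bar B)\otimes\E^{ev}_\K .$$
Each is given by the generating series of the forms in (Q.1.1). So $U$ is the smallest subspace of $H^{2,0}(\bar B)$ modulo which either one vanishes.

We use primes for the same objects on $Y'$.

\no{Q.7}{\bf Lemma.} {\sl Over a suitable field $\K$ we have $\EE[0]\cong\EE'[0]$.}

\pf Amalgamate the fields of (Q.5) into one algebraically closed field $\K$, and compose the graphs of the maps $L$. We obtain an affine subspace $\mathfrak c\subset\mathfrak m_\K\times\mathfrak m'_\K$ which surjects onto both factors, and such that $\EE[\mu]\cong\EE'[\mu']$ for $(\mu,\mu')\in\mathfrak c$.

Choose $(0,\mu_0)\in\mathfrak c$. If $(\mu,\mu')\in\mathfrak c$, then $(-\mu,2\mu_0-\mu')\in\mathfrak c$. By (Q.6)(1), applied at both ends,
$$\EE'[-\mu']\cong\EE'[\mu']\cong\EE'[2\mu_0-\mu']\qquad\hbox{for all }\mu'.$$
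So for $t\in\mathbf Z$ the isomorphism class of $\EE'[t\mu_0]$ depends only on the parity of $t$.

The algebras $\QQ'[t\mu_0]$ all agree modulo the nilpotent ideal generated by $R_0^{>0}$. So their idempotents lift over $\K[t]$, and $\EE'[t\mu_0]$ is an algebraic family. The set of $t\in\K$ with $\EE'[t\mu_0]\cong\EE'[0]$ is constructible and infinite, hence cofinite. The same is true with $\EE'[\mu_0]$ in place of $\EE'[0]$. The two sets meet. Therefore $\EE'[0]\cong\EE'[\mu_0]\cong\EE[0]$.\qed

\no{Q.8}{\it End of the proof of Theorem (Q.2).}

By symmetry it suffices to prove $U\subset U'$. For $a\in\E^{ev}$, the coefficients of $a\,*_0$ on $H^3(X)$ are combinations of Hodge endomorphisms. Since $\mathrm{End}\,J(X)=\mathbf Z$, this operator is a scalar $\chi(a)$. So $H^3(X)_\K$ lies in one local factor $C$ of $(\E_\K,*_0)$. Let $e$ be its unit. For $\alpha\in\E^{2,1}$, associativity gives
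$$c(a*_0b,\alpha)=\chi(a)\,c(b,\alpha)+\chi(b)\,c(a,\alpha).$$
Hence $c(\,\cdot\,,\alpha)$ kills $e$ and the other local factors. Also $R_0\otimes C$ is a local factor of $\QQ[0]$, of rank $\dim C^{ev}$.

Suppose that $\dim C^{ev}\le2$. Given $\alpha\ne0$, choose $\beta\in\E^{1,2}$ with $\int_X\alpha\beta\neq0$. The product $s$ of $\alpha$ and $\beta$ is a non-zero nilpotent in $C^{ev}$, so $e$ and $s$ span $C^{ev}$. The product of $s$ and $\alpha$ in $\QQ[0]$ vanishes, by supercommutativity. So $c(s,\alpha)=0$, and $U=0$.

Suppose that $\dim C^{ev}\ge3$, and put $R'=R_0/U'$. Over $R'$ the product of $\QQ'[0]$ is constant, by (Q.6)(2). So (Q.7) gives an isomorphism
$$\varphi=1+\varphi_1+\varphi_2:\ (R'\otimes C,\ *_0+c)\longrightarrow(R'\otimes C,\ *_0),$$
where $\varphi_k$ raises the degree in $R'$ by $k$. The term $\varphi_1$ is a nilpotent derivation of $*_0$. After composing with $\exp(-\varphi_1)$ we may assume $\varphi_1=0$. Let $a\in C^{ev}$ and $\alpha\in\E^{2,1}$. Since $\varphi_2$ preserves the parity of $C$, we get
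$$c(a,\alpha)=\varphi_2(a)*_0\alpha+a*_0\varphi_2(\alpha)-\varphi_2(a*_0\alpha)=\chi(\varphi_2(a))\,\alpha .$$
The left side lies in $R'\otimes\E^{1,2}_\K$ and the right side in $R'\otimes\E^{2,1}_\K$. So both vanish, and $U\subset U'$.\qed

\sect{N. Six nodes and six lines.}

\no{N.0}In this section we describe the general fiber of the Griffiths map, with ordered nodes, as a Galois cover of Donagi's cubic.

\no{N.1}{\it The family.}

Let $p_1,\dots,p_6\in\PP^3$ be points of which no four are coplanar. Let $T$ be their blow-up, with hyperplane class $H$ and exceptional divisors $E_i$. Put $A=2H-\sum E_i$. The following is classical [Co], [DO]. The system $|A|$ defines a morphism of degree two to $\PP^3$, branched along a Kummer quartic. Its Stein factorization $T\to T_0$ contracts exactly sixteen curves: the lines $\ell_{ij}=p_ip_j$ and the twisted cubic $\ell_0$ through the six points. The system $|2A|\cong\PP^{10}$ embeds $T_0$.

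Sections $s\in H^0(T,2A)$ are quartic forms singular at the $p_i$. Fix $p_1,\dots,p_5$ in standard position. These forms then make up a vector bundle $\mathcal V$ over an open set $\mathcal C\subset\C^3$. Let $\hat\M\subset\mathcal V$ be the open set where the $p_i$ are ordinary nodes and are the only singular points. The variety $\M=\hat\M/\C^*$ is irreducible of dimension $13$, and $\M/S_6$ parametrizes the isomorphism classes of our double solids.

Blowing up the nodes of the double solid gives the smooth double cover $X=\{y^2=s\}$ of $T$. These covers form a family over $\hat\M$. By [C1] we have $b_2(X)=7$ and $b_3(X)=8$. So the covering involution $\iota$ acts on $H^k(X)$ by $(-1)^k$. We have the Griffiths map $j:\M\to\mathcal A_4$.

Since $\M$ is irreducible, an algebraic property of its general point remains true after any permutation of the nodes. We refer to this as {\it symmetry}.

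\no{N.2}{\it The six Prym curves.}

Let $X$ be general. Projection from $p_i$ is a rational conic bundle structure on $X$. Its discriminant is a plane sextic with five nodes, at the images of the other $p_j$. Blow them up, and denote the line class by $h$ and the exceptional classes by $e_j$. We get a del Pezzo quartic $S_i\subset\PP^4$ and a canonical curve $C_i\in|-2K_{S_i}|$ of genus $5$.

The components of the singular conics form a connected \'etale double cover $\tilde C_i\to C_i$, which is a point $c_i\in\mathcal R_5$. Its Prym variety is $J(X)$, and the Abel--Jacobi map from $J(\tilde C_i)$ is $1-\iota$, up to sign [B], [C1]. The map $c_i:\M\dashrightarrow\mathcal R_5$ is dominant [ILS]. The planes through $p_i$ and $p_j$ cut out a pencil $L_{ij}=(h-e_j)|_{C_i}$ of degree $4$.

\no{N.2.1}{\bf Lemma.} {\sl The general $X\in\M$ is determined by $C_1$ and the pencils $L_{12},\dots,L_{15}$. The pair $(c_i,L_{ij})$ is general among pairs consisting of a point of $\mathcal R_5$ and a $g^1_4$.}

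\pf The pencil of quadrics through $S_1$ contains five cones. The rulings of the $j$-th cone cut out $L_{1j}$ and $K_{C_1}-L_{1j}$ on $C_1$. So the given pencils determine $S_1$ and the classes $h-e_2,\dots,h-e_5$. We have $2h=K_{S_1}+\sum_j(h-e_j)$, and $K_{S_1}$ is not divisible by $2$. So they determine $h-e_6$ and $h$ as well.

The branch surface of $X\to T$ is the double cover of $S_1$ branched along $C_1$. It is a K3 surface with $13$ moduli, so its Picard number is $7$ for very general $X$. Let $r_1,\dots,r_6$ be its curves over the nodes. We know $r_2,\dots,r_6$ and $h=H-r_1$. In the orthogonal of $r_2,\dots,r_6$, the equations $r^2=-2$, $r\cdot h=2$ have the two solutions $r_1$ and $2h-r_1$. The involution over $S_1$ exchanges them. So $H$ is determined up to an automorphism, and so is the quartic with its ordered nodes.

The general fiber of $c_1$ is a curve. Along it some $L_{1j}$ must move, and by symmetry each does. For general $C$ of genus $5$, the curve $W^1_4(C)$ is smooth and irreducible of genus $11$ [ACGH]. This gives the second statement.\qed

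\no{N.3}{\it The tetragonal construction.}

Let $c=(\tilde C\to C)\in\mathcal R_5$ and $L\in W^1_4(C)$ be general. The effective divisors on $\tilde C$ with norm in $|L|$ form two smooth irreducible curves of degree $8$ over $|L|$, one in each component of $\mathrm{Nm}^{-1}(L)$. With their involutions they define two points $c',c''\in\mathcal R_5$, the {\it partners} of $(c,L)$. The three covers have the same Prym variety. The construction is symmetric: any two of them are the partners of the third for a suitable pencil [Do, \S2]. We use the following result.

\no{N.3.1}{\bf Theorem} (Donagi [Do, Theorems 5.1--5.3]). {\sl A general $J\in\mathcal A_4$ determines a general cubic threefold $V$. The fiber of the proper Prym map over $J$ is a connected \'etale double cover $\tilde F$ of the surface $F$ of lines on $V$. Two points of $\tilde F$ are related by a tetragonal construction if and only if their lines meet.}

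\smallskip
Write $\lambda$ for the involution of $\tilde F$ over $F$.

\no{N.3.2}{\bf Lemma.} {\sl For general $c$, the pairs formed by a pencil and one of its partners make up an irreducible curve. A general partner comes from only one pencil.}

\pf The pairs form an open part of an \'etale double cover $Z$ of $W^1_4(C)$. So $Z$ is a curve of genus $21$, or two curves of genus $11$. The lines which meet a general line form a smooth ample curve of genus $11$ in $F$ [CG]. Its preimage in $\tilde F$ is connected of genus $21$, and $Z$ dominates it by (N.3.1). Hence $Z$ is connected and the map is birational.\qed

\no{N.4}{\bf Lemma.} {\sl For general $X$, the cover $c_j$ is a partner of $(c_i,L_{ij})$.}

\pf Take a general plane through $p_i$ and $p_j$. Its divisors in $|L_{ij}|$ and $|L_{ji}|$ are the four tangents to the branch curve from $p_i$, and the four from $p_j$. A tangent $m$ of the first kind meets a tangent $m'$ of the second kind outside the branch curve. So each of the two curves over $m'$ meets exactly one of the two curves over $m$. In this way a point of $\tilde C_j$ lifts a divisor of $|L_{ij}|$ to $\tilde C_i$. We get an $\iota$-equivariant map from $\tilde C_j$ to one of the two curves of (N.3). Both are irreducible of degree $8$ over the pencil, so the map is an isomorphism.\qed

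\smallskip
Let $c_{ij}=c_{ji}$ be the other partner. Denote the lines of $c_i$ and $c_{ij}$ by $l_i$ and $l_{ij}$.

Take four of the nodes as coordinate points. The standard Cremona transformation $x_k\mapsto1/x_k$ sends $s$ to the quartic $(x_1x_2x_3x_4)^2s(1/x)$. This defines a birational involution of $\M$ which preserves the birational class of $X$. Let $W$ be the group generated by these involutions and $S_6$. Let $G\subset\{\pm1\}^6$ be the group of even sign changes.

\no{N.5}{\bf Proposition.} {\sl Let $J$ be general, and let $X$ be a general point of any component of the threefold $\Phi=j^{-1}(J)\subset\M$.

{\bf (i).} The $l_i$ are the six lines through a general point $x=x(X)$ of $V$. The line $l_{ij}$ is the third line in the plane of $l_i$ and $l_j$.

{\bf (ii).} If $c',c''$ are the partners of a general $(c,L)$, then $\lambda c',\lambda c''$ are the partners of $(c,K_C-L)$.

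{\bf (iii).} $W=G\rtimes S_6$ is the Weyl group of type $D_6$. An element $\varepsilon\in G$ applies $\lambda$ to $c_i$ if $\varepsilon_i=-1$, and to $c_{ij}$ if $\varepsilon_i\varepsilon_j=-1$. It fixes them otherwise. The general fibers of $x:\Phi\dashrightarrow V$ are free $W$-orbits.

{\bf (iv).} The group $G\rtimes A_6$ preserves each component of $\Phi$.}

\pf (i). By (N.2.1), (N.3.2) and (N.4), both $(l_i,l_j)$ and $(l_i,l_{ij})$ are general pairs of incident lines. Six distinct lines which meet pairwise are coplanar or concurrent, and a plane contains at most three lines of $V$. So the $l_i$ are concurrent. The line $l_{ij}$ meets $l_i$ and $l_j$ and differs from both. So it is the third line in their plane, or it is some $l_k$. In the second case, by symmetry, it would equal all four remaining $l_k$.

(ii). Apply the Cremona transformation at $p_1,\dots,p_4$, and mark the new objects by a star. For $i\le4$ it acts on the lines through $p_i$ by a quadratic transformation of the plane. So $c_i^*=c_i$ for $i\le4$, and
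$$L_{15}^*=K_{C_1}-L_{16},\qquad L^*_{16}=K_{C_1}-L_{15}.$$
Hence $J$ and $x$ are unchanged, and $l_5^*$ is $l_5$ or $l_6$. By (N.3.2), $c_5^*$ is neither $c_5$ nor $c_6$. If $\lambda c_5$ were a partner of $(c_1,K_{C_1}-L_{16})$, then by symmetry so would be $\lambda c_2,\lambda c_3,\lambda c_4$. There are only two partners, so $c_5^*=\lambda c_6$. The triple $(c_1,L_{16},c_6)$ is general, so this proves (ii).

(iii). Likewise $c_6^*=\lambda c_5$. Composing with the transposition $(56)$, we get an element of $W$ which applies $\lambda$ to $c_5,c_6$ and fixes $c_1,\dots,c_4$. By (N.2.1) and (N.3.2), $X$ is determined by $c_1,\dots,c_5$. So the conjugates of this element generate a copy of $G$, and $W=G\rtimes S_6$ acts generically freely. The action on the $c_{ij}$ follows from (ii). If $x(X)=x(X')$, we can use $S_6$ to match the six lines, and then $G$ to match $c_1,\dots,c_5$. After this $X=X'$.

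(iv). Monodromy over $\mathcal A_4$ is transitive on the components of $\Phi$ and commutes with $W$. So all components have the same stabilizer, which is normal in $W$. The stabilizer is transitive on the six lines, because the universal line over $F$ is irreducible. So its image in $S_6$ contains $A_6$. Taking commutators with $G$, we see that it contains $G$.\qed

\sect{T. The twenty-one forms.}

\no{T.0}In this section we compute $U$ over the fiber $\Phi$, and study its elements of rank one.

\no{T.1}{\it Notation.}

Fix a very general $J\in\mathcal A_4$. Its Hodge group is $Sp_8$. So $\mathrm{End}\,J=\mathbf Z$, and the primitive part $\mathsf P$ of $H^2(J,\mathbf Q)$ is a simple Hodge structure with only scalar endomorphisms. Put $\HH=\mathsf P^{2,0}=\wedge^2H^{1,0}(J)$.

Let $B$ be a connected component of the variety of points $s\in\hat\M$ together with a polarized isomorphism $J(X_s)\cong J$. It is smooth, and lies over a component $\Phi_0$ of $\Phi$. Frame the family over $B$ by polynomials in $H,E_i$ and by the anti-invariant classes of degree $3$. It is even by (Q.1.2).

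A {\it $J$-form} on a smooth variety $B'$ is a linear map $\HH\to\Omega^2[B']$. We identify forms with their pull-backs under dominant maps. The correlators in (Q.1.1) are skew in $\alpha,\beta$, so they are $J$-forms. The properties of $\mathsf P$ give:

\no{T.1.1}{\sl The map $\mathrm{Hom}_{Hodge}(\mathsf P,H^2_p(B'))\otimes_{\mathbf Q}\HH\to\Omega^2[B']$ is injective. Hence a space of $J$-forms which are complex combinations of Hodge morphisms is determined by the span of its values.}

\smallskip
A rational map $a:B'\dashrightarrow J$ gives the $J$-form $a^*$, and $(-a)^*=a^*$. If $a=AJ(z)$ for a family $z$ of homologically trivial $1$-cycles, then $a^*\alpha=\int_z\alpha$ for $\alpha\in H^{1,0}(J)=\E^{2,1}$. We use three kinds of $J$-forms.

(1). For $D\in\mathrm{Pic}\,T$, let $\gamma(D)$ send $\alpha\wedge\beta$ to the $(2,0)$-part of $f_*(D\alpha\beta)$.

(2). For general $X$, each of the sixteen curves $\ell$ splits in $X$ into two disjoint curves $\ell^\pm$. Put $\kappa_\ell=AJ(\ell^+-\ell^-)^*$, and $\kappa_{ij}=\kappa_{\ell_{ij}}$.

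(3). For $c\in\tilde F$ let $u:\tilde C\to J$ be the map $p\mapsto(1-\iota)(p-\iota p)$. For a family of effective divisors $D=\sum p_k$ on the curves $C$, choose lifts $\tilde p_k$ and put $q(D)=\sum u(\tilde p_k)^*$. This is additive in $D$. It depends only on the linear equivalence class of $D$, since holomorphic forms on a projective bundle come from the base.

In particular $\omega=q(K_C)$ is a $J$-form on $\tilde F$, and it comes from a Hodge morphism. On $\Phi$ we get twenty-one $J$-forms
$$\omega_i=c_i^*\omega,\qquad\omega_{ij}=c_{ij}^*\omega .$$
Let $\mathcal S$ be their span on $\Phi_0$. We write $q_i$ for $q$ on the curves $C_i$.

\no{T.2}{\bf Lemma.} {\sl Each correlator in (Q.1.1) is a linear combination of the $\gamma(D)$ and the $\kappa_\ell$.}

\pf The correlator is the integral of $\alpha\otimes\beta$ over an algebraic cycle on the fiber square of the family, and this cycle is defined over all of $\hat\M$. Extend the family and the cycle over $\mathcal V$. The fiber square maps to the relative square of $T$ over $\mathcal C$. Over $(t,t')$ it is given by $s(t)=y^2$, $s(t')=y'^2$. These conditions on $s$ are independent, unless $t=t'$ or both points lie on one of the sixteen curves.

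Over the complement of these loci, the fiber square is a tower of affine bundles. The preimage of the diagonal is the union of the diagonal of $\X$ and the graph of $\iota$. The preimage of $\ell\times\ell$ is the union of the two loci $y'=\pm y$. Each of these pieces is a tower of affine bundles over its image, and $\mathcal C$ has trivial Chow groups. By the localization sequence, our cycle is a rational combination of polynomials in the divisors of the two copies of $T$, restricted to the whole square or to one of these pieces.

Classes of the first kind are invariant under $\iota\times1$, so they kill $\alpha\otimes\beta$. In degree two on the base, the diagonal and the graph give $\pm\gamma(D)$. The pieces over $\ell\times\ell$ give multiples of $\int_{\ell^+}\alpha\wedge\int_{\ell^+}\beta$, hence of $\kappa_\ell$.\qed

\no{T.3}{\bf Lemma.} {\sl We have
$$-4\gamma(H-E_i)=q_i(h),\qquad -4\gamma(H-E_i-E_j)=q_i(L_{ij})+2\kappa_{ij}.$$}

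\pf Let $\Sigma\subset X$ lie over the proper transform of a general plane through $p_i$, respectively through $p_i$ and $p_j$. It is a smooth rational surface, fibered in conics, with an $\iota$-invariant bisection over $E_i$. So the anti-invariant part of $H^2(\Sigma)$ has an orthogonal basis of differences $z$ of components of fibers. There is one with $z^2=-4$ for each point of the divisor in $|h|$, respectively $|L_{ij}|$, and its Abel--Jacobi image is given by $u$. In the second case there is also $z=\ell_{ij}^+-\ell_{ij}^-$, with $z^2=-2$.

After a base change all these cycles are defined. Since $\alpha$ is anti-invariant, its restriction to the family of surfaces $\Sigma$ is $\sum_z(z^2)^{-1}(\int_z\alpha)[z]$. Hence
$$\int_\Sigma\alpha\beta=\sum_z(z^2)^{-1}\int_z\alpha\wedge\int_z\beta .\qquad\hbox{\qed}$$

\no{T.4}{\bf Lemma.} {\sl We have $\lambda^*\omega=-\omega$ and $2q_i(L_{ij})=\omega_i+\omega_j+\omega_{ij}$.}

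\pf By (T.3), $q_i(L_{ij})=q_j(L_{ji})$. So the three members of a general tetragonal triple give the same form $q(L)$. By (N.5)(ii) we have four triples
$$(c,c',c''),\quad(c,\lambda c',\lambda c''),\quad(\lambda c,c',\lambda c''),\quad(\lambda c,\lambda c',c''),$$
where $(c,c',c'')=(c_i,c_j,c_{ij})$. Call their forms $t_0,t_1,t_2,t_3$. The identity $q(L)+q(K_C-L)=\omega$ gives
$$\omega(c)=t_0+t_1,\quad\omega(c')=t_0+t_2,\quad\omega(c'')=t_0+t_3,$$
$$\omega(\lambda c)=t_2+t_3,\quad\omega(\lambda c')=t_1+t_3 .$$
So $\sum t_k=\omega(c)+\omega(\lambda c)=\omega(c')+\omega(\lambda c')$. The values of this sum are $2$-forms on a threefold, with the directions of both $l_i$ and $l_j$ in their kernels. Hence $\sum t_k=0$, and both formulas follow.\qed

\no{T.5}{\bf Lemma.} {\sl All the $\gamma(D)$ and $\kappa_\ell$ lie in $\mathcal S$.}

\pf By (T.3) they are $J$-forms on $\Phi$. A standard Cremona transformation flops six of the sixteen curves, is an isomorphism elsewhere, and preserves $A$. So it permutes the points $\pm AJ(\ell^+-\ell^-)$. It is an isomorphism near a general member of $|A|$, and it matches the anti-invariant classes of degree $3$ there. Hence $\sum\kappa_\ell$ and $\gamma(A)$ are $W$-invariant. By (N.5)(iii) their values descend to holomorphic $2$-forms on $V$. So both are zero.

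Now work modulo $\mathcal S$. By (T.4), $q_i(L_{ij})\equiv0$. Since $2h=\sum_jL_{ij}-K_{C_i}$, also $q_i(h)\equiv0$. By (T.3), $\gamma(E_i)\equiv\gamma(H)$ and $\kappa_{ij}\equiv2\gamma(H)$. Then $0=\gamma(A)\equiv-4\gamma(H)$. Finally $\kappa_{\ell_0}=-\sum\kappa_{ij}$.\qed

\no{T.6}{\it The twenty-one forms at a general point.}

Let $a$ run through the indices $i$ and $ij$. At a general point, identify the tangent space of $\Phi$ with $T_xV$, and use a volume form to identify $2$-forms with vectors. Since $\omega_a$ comes from a surface, we can write
$$\omega_a=\phi_a\otimes\xi_a,\qquad\phi_a\in\HH^*,\quad 0\neq\xi_a\in T_xV,$$
where $\xi_a$ is the direction in which $l_a$ stays fixed. The second fundamental form of $V$ at $x$ is non-degenerate. Identify $T_xV$ with $\mathrm{Sym}^2\C^2$ so that its null vectors are the squares.

\no{T.6.1}{\bf Lemma.} {\sl One can take $\xi_i=v_i^2$ and $\xi_{ij}=v_iv_j$, with pairwise independent $v_1,\dots,v_6\in\C^2$.}

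\pf The vector $\xi_i$ is the direction of $l_i$, so it is null. Let $x$ move with $l_{ij}$ fixed. Then $l_{ij}$ stays in the tangent hyperplane at $x$. Differentiating this condition, we find that $\xi_{ij}$ is orthogonal, for the second fundamental form, to the plane spanned by $x$ and $l_{ij}$. So it is orthogonal to $v_i^2$ and $v_j^2$.\qed

\no{T.6.2}{\bf Lemma.} {\sl Any four of $\phi_1,\dots,\phi_6$ are linearly independent. In particular $\omega\ne0$.}

\pf Put $c=c_1$ and $C=C_1$. The map $u$ is an immersion, and its Gauss map is the Prym-canonical map $C\to\PP(T_0J)=\PP^3$. We need two standard facts about a general $c$. First, the image lies on no quadric. Indeed the Prym map is dominant, and its codifferential is the restriction of quadrics to this curve [B]. Second, the map is an embedding. Otherwise $C$ would have a $g^1_4$ with two divisors of the form $2p+2p'$, and such curves have only $11$ moduli.

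A vector $0\ne w\in T_c\tilde F$ deforms $u$, and gives a section $n_w$ of its normal bundle. This section is not zero, because the curve moves in moduli. Define
$$\rho_w:\HH\to H^0(K_C),\qquad\theta\mapsto\theta(du,n_w).$$
This is the Pl\"ucker map of a family of lines in $\PP^3$, one through each point of $C$.

We claim that $\rho_w$ has rank at least $4$. If not, these lines lie in a plane of the Pl\"ucker space. Then they lie on a surface of degree at most two, which is excluded, or they all pass through one point $[e]$. In the last case $n_w=g\cdot e$ modulo $du$, where $g$ is a rational function on $\tilde C$ with $g\circ\iota=-g$. Since $C$ is embedded, $g$ has at most two simple poles. The curve $\tilde C$ is not hyperelliptic, so $g$ is constant, hence zero. This proves the claim.

Consider $q(L)$ on the threefold of pairs $(c,L)$. Let $v\in T_LW^1_4(C)\subset H^0(K_C)^*$, and let $\tilde w$ be any lift of $w$. Along $v$, the points $u(\tilde p_k)$ move tangentially to the curve. Along $\tilde w$, they move by $n_w$ modulo $du$. Summing over the points, we get
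$$q(L)(\theta)(v,\tilde w)=\langle v,\rho_w(\theta)\rangle .$$

Apply this through the generically \'etale map $X\mapsto(c_1,L_{1j})$. It sends $\xi_1$ to a non-zero vector $v^{(j)}$ tangent to $W^1_4(C)$. The vectors $\xi_{1j}=v_1v_j$ are proportional modulo $\xi_1$, so their images in $T_c\tilde F$ are non-zero multiples of one vector $w$. By (T.4),
$$2q_1(L_{1j})(\xi_1,\xi_{1j})=\omega_j(\xi_1,\xi_{1j}).$$
Hence $\phi_j$ is a non-zero multiple of $v^{(j)}\circ\rho_w$.

The vector $v^{(j)}$ annihilates $H^0(L_{1j})\cdot H^0(K_C-L_{1j})$. So it is the vertex of the $j$-th quadric cone through $S_1$. The five vertices are independent. Hence $\phi_2,\dots,\phi_6$ span a space of dimension at least $4$. By symmetry, any four of the $\phi_i$ are independent.\qed

\no{T.7}{\bf Proposition.} {\sl The twenty-one forms are a basis of $\mathcal S$, and $U(\X/B)$ is the span of their values.}

\pf The group $G$ preserves $\Phi_0$. By (N.5) and (T.4), it acts on $\omega_i$ and $\omega_{ij}$ by the characters $\varepsilon_i$ and $\varepsilon_i\varepsilon_j$. These characters are distinct, and the forms are non-zero. So they are independent.

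By (T.2) and (T.5), the correlators span a subspace $\mathcal S'\subset\mathcal S$. The group $G$ acts by birational maps of the threefolds. So it preserves $U$ by Theorem (Q.2), and it preserves $\mathcal S'$ by (T.1.1). By (T.3) and (T.4), $\mathcal S'$ contains
$$-16\gamma(H-E_i)=3\omega_i+\sum_{j\ne i}(\omega_j+\omega_{ij}).$$
Therefore it contains each summand, and $\mathcal S'=\mathcal S$.\qed

\smallskip
A non-zero $J$-form has {\it rank one} if its values at a general point span a line. The $\omega_a$ have rank one.

\no{T.8}{\bf Proposition.} {\sl An element of rank one in $\mathcal S$ is a multiple of some $\omega_i$, or is a combination of the $\omega_{ij}$ alone.}

\pf Let $\sum m_a\omega_a$ have rank one. So do its transforms under $G$. Expand the $2\times2$ minors and separate the characters of $G$. For each character we get
$$\sum m_am_b\,(\phi_a\wedge\phi_b)\otimes(\xi_a\wedge\xi_b)=0,\eqno(*)$$
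where the sum runs over the pairs $\{a,b\}$ whose characters have the given product.

For the character $\varepsilon_1$ the pairs are $\{j,1j\}$, $j\neq1$. Put $b_j=m_jm_{1j}\,\phi_j\wedge\phi_{1j}$. The bivectors $\xi_j\wedge\xi_{1j}$ represent five distinct tangents to a conic, so any three are independent. Hence any three of the $b_j$ satisfy a linear relation with all coefficients non-zero.

Suppose that some $b_j\ne0$. Then at least four are non-zero. Either they are all proportional, or they are pairwise non-proportional members of one pencil. A pencil which contains three decomposable bivectors consists of decomposable bivectors, whose planes lie in one $3$-dimensional space. In both cases four of the $\phi_j$ are dependent, against (T.6.2). So all $b_j=0$. The pair $(l_j,l_{1j})$ is a general incident pair, like $(l_1,l_2)$, so $\phi_j\wedge\phi_{1j}\ne0$. The same argument applies to each $\varepsilon_i$. We conclude that
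$$m_jm_{ij}=0\qquad\hbox{for all }i\ne j.\eqno(**)$$

Now assume that some $m_i\neq0$, say $m_1\ne0$. Then all $m_{1j}=0$. For the character $\varepsilon_1\varepsilon_3\varepsilon_4=\varepsilon_2\varepsilon_5\varepsilon_6$, the pairs which can still contribute are $\{1,34\}$, $\{2,56\}$, $\{5,26\}$, $\{6,25\}$. By $(**)$, at most one of the last three does. If $m_{34}\ne0$, then $(*)$ gives $\phi_{34}\in\langle\phi_1,\phi_k\rangle$ for some $k\in\{2,5,6\}$. This would hold at the general point of $\M$. By symmetry,
$$\phi_{34}\in\langle\phi_1,\phi_2\rangle\cap\langle\phi_5,\phi_6\rangle=0,$$
which is false. So $m_{34}=0$, and in the same way all $m_{ij}=0$. Finally the character $\varepsilon_1\varepsilon_j$ gives $m_1m_j=0$ for $j\ne1$.\qed

\sect{F. The birational orbits in the fiber.}

\no{F.0}In this section we prove the main theorem. We use the following case of a theorem of Hwang [Hw, Theorem 1.1]. {\sl Let $\sigma$ be a biholomorphic map between connected Euclidean open subsets of a smooth cubic threefold $V$. If $\sigma$ and $\sigma^{-1}$ send germs of lines to germs of lines, then $\sigma$ extends to an automorphism of $V$.}

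\no{F.1}{\bf Proposition.} {\sl Let $\Gamma$ be a smooth irreducible variety with morphisms $p,p':\Gamma\to\hat\M$, where $p$ is dominant. Suppose that the two pulled-back families are birational over $\Gamma$. Then $p'=g\circ p$, as rational maps to $\M$, for some $g\in W$.}

\pf The very general $J(X)$ is simple and is not a jacobian. So $j\circ p=j\circ p'$, by [CG]. Fix a very general $J$. Replace $\Gamma$ by a component of the variety of its points over $J$, together with identifications of both intermediate jacobians with $J$. Since $W$ is finite, it is enough to prove the statement there.

Both families are now pulled back from even families as in (T.1). Regard $p$ and $p'$ as maps to components $\Phi_0$ and $\Phi_0'$ of $\Phi$. Let $\mathcal S$ and $\mathcal S'$ be the spans of the twenty-one forms on these components. By (Q.2), (T.7) and (T.1.1),
$$p^*\mathcal S=p'^*\mathcal S' .$$
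At a general point of $\Gamma$, the common kernel of the forms on the left is $\ker dp$, of codimension $3$. It contains $\ker dp'$. So the two kernels agree, and $p'$ is dominant. Near a general point we therefore have $x\circ p'=\sigma\circ x\circ p$, where $\sigma$ is a local biholomorphism of $V$. It identifies $\mathcal S$ with $\mathcal S'$, and it preserves rank one.

We claim that $d\sigma$ sends the six directions $v_i^2$ to the six directions of lines at $\sigma(x)$. Let $Z\subset\PP(\mathcal S)$ be the set of elements of rank one. Call a point of $Z$ {\it free} if it is not in the span of the other points of $Z$. By (T.8), the six $\omega_i$ are free. Every free point is one of the twenty-one $\omega_a$, since these span $\mathcal S$. The group $A_6$ preserves $\Phi_0$ and is transitive on the $\omega_{ij}$. So there are two cases.

(a). The free points are the six $\omega_i$. Then $\sigma$ matches them with the six $\omega_i$ in $\mathcal S'$, and it matches their kernels. This is the claim.

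(b). All twenty-one points are free. Then $d\sigma$ matches the two configurations $\{v_iv_j:\ i\le j\}$. The only lines in $\PP(T_xV)$ which contain six points of this configuration are the tangents to the conic at the points $v_i^2$. Indeed, a line which is not tangent defines an involution of $\PP^1$, and contains at most four of the points. The $v_i^2$ are the points of the configuration which lie on exactly one of these six tangents. The claim follows again.

So $\sigma$ and its inverse send germs of lines to germs of lines. By (F.0), $\sigma$ extends to an automorphism of $V$. A general cubic threefold has no non-trivial automorphisms. Hence $x\circ p'=x\circ p$, and (N.5)(iii) completes the proof.\qed

\no{F.2}{\it The birational orbit of a quartic double solid with six nodes.}

\smallskip
{\sc Theorem.} {\sl Consider the quartic double solids whose singular points are six ordinary nodes, no four of them over a plane. Let $X$ be a very general one. Let $J$ be the intermediate jacobian of its resolution, and let $V$ be Donagi's cubic threefold of $J$.

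{\bf (1).} Another such double solid $X'$ is birational to $X$ if and only if its branch quartic is obtained from that of $X$ by projectivities and standard Cremona transformations centered at four nodes. In particular, the branch K3 surfaces of $X$ and $X'$ are then isomorphic.

{\bf (2).} The birational orbit of $X$ consists of exactly $32$ isomorphism classes.

{\bf (3).} The fiber of the Griffiths map through $X$ has dimension three and maps to $V$ with degree $32$. The orbit of $X$ is the fiber of this map over $x(X)$. Thus the pair $(J,x(X))$ determines the birational class of $X$, and is determined by it.}

\pf The graphs of birational maps between members of the family are parametrized by countably many locally closed subsets of relative Hilbert schemes. So the birational pairs in $\hat\M\times\hat\M$ are the images of countably many smooth irreducible varieties $\Gamma$, over each of which the two families are birational. A very general $X$ avoids the first projection of every $\Gamma$ for which this projection is not dominant. It also lies in the domain of definition of every $g\in W$.

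If $X'$ is birational to $X$, then $(X,X')$ comes from some $\Gamma$ as in (F.1). So $X'=gX$ for some $g\in W$. Conversely, $W$ preserves birational classes. This proves (1). By (N.5)(iii), the orbit $WX$ is free and is a fiber of $x$. Forgetting the order of the nodes leaves $|W|/|S_6|=32$ points. This proves (2) and (3).\qed

\sect{References}

\parindent=0pt\parskip=3pt

[ACGH] E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, {\it Geometry of algebraic curves I.} Springer (1985).

[AKMW] D. Abramovich, K. Karu, K. Matsuki, J. W\l odarczyk, {\it Torification and factorization of birational maps.} J. Amer. Math. Soc., 15 (2002), 531--572.

[B] A. Beauville, {\it Vari\'et\'es de Prym et jacobiennes interm\'ediaires.} Ann. Sci. \'Ec. Norm. Sup., 10 (1977), 309--391.

[BF] K. Behrend, B. Fantechi, {\it The intrinsic normal cone.} Invent. Math., 128 (1997), 45--88.

[C1] H. Clemens, {\it Double solids.} Adv. Math., 47 (1983), 107--230.

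[C2] H. Clemens, {\it The fiber of the Prym map and the period map for double solids, as given by Ron Donagi.} Preprint, Univ. of Utah (quoted from [Il]).

[CG] H. Clemens, P. Griffiths, {\it The intermediate Jacobian of the cubic threefold.} Ann. Math., 95 (1972), 281--356.

[CKPZ] L. Cavenaghi, L. Katzarkov, D. Pomerleano, Z. Zhang, {\it An atomic approach to Shokurov's conic-bundle conjecture.} arXiv:2610.41174.

[Co] A. Coble, {\it Algebraic geometry and theta functions.} AMS Colloq. Publ., 10 (1929).

[CPS] I. Cheltsov, V. Przyjalkowski, C. Shramov, {\it Which quartic double solids are rational?} J. Algebraic Geom., 28 (2019), 201--243.

[De] P. Deligne, {\it Th\'eorie de Hodge II.} Publ. Math. IH\'ES, 40 (1971), 5--57.

[DIM] O. Debarre, A. Iliev, L. Manivel, {\it On the period map for prime Fano threefolds of degree 10.} J. Algebraic Geom., 21 (2012), 21--59.

[DK] O. Debarre, A. Kuznetsov, {\it Gushel--Mukai varieties: intermediate Jacobians.} \'Epijournal G\'eom. Alg\'ebrique, 4 (2020).

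[Do] R. Donagi, {\it The fibers of the Prym map.} Contemp. Math., 136 (1992), 55--125.

[DO] I. Dolgachev, D. Ortland, {\it Point sets in projective spaces and theta functions.} Ast\'erisque, 165 (1988).

[Hw] J.-M. Hwang, {\it Geometry of webs of algebraic curves.} Duke Math. J., 166 (2017), 495--536.

[Il] A. Iliev, {\it The fiber of the Griffiths map for the non-hyperelliptic Fano threefolds of genus 6.} arXiv preprint (1995).

[ILS] E. Izadi, M. Lo Giudice, G. K. Sankaran, {\it The moduli space of \'etale double covers of genus 5 curves is unirational.} Pacific J. Math., 239 (2009), 39--52.

[IM] V. Iskovskikh, Yu. Manin, {\it Three-dimensional quartics and counterexamples to the L\"uroth problem.} Math. USSR Sbornik, 15 (1971), 141--166.

[Ir1] H. Iritani, {\it Quantum cohomology of blowups.} arXiv:2307.13555.

[Ir2] H. Iritani, {\it Notes on the decomposition theorem for blowups.} arXiv:2604.10028.

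[Iz] E. Izadi, {\it The geometric structure of $\mathcal A_4$, the structure of the Prym map, double solids and $\Gamma_{00}$-divisors.} J. Reine Angew. Math., 462 (1995), 93--158.

[KKPY] L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, {\it Birational invariants from Hodge structures and quantum multiplication.} arXiv:2508.05105.

[Mu] D. Mumford, {\it Rational equivalence of $0$-cycles on surfaces.} J. Math. Kyoto Univ., 9 (1969), 195--204.

[Vo1] C. Voisin, {\it The generalized Hodge and Bloch conjectures are equivalent for general complete intersections.} Ann. Sci. \'Ec. Norm. Sup., 46 (2013), 449--475.

[Vo2] C. Voisin, {\it On the stable birational type of Fano threefolds.} arXiv:2611.14417.

\end{document}
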